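# ON SURFACE GROUPS AND PRODUCTS OF LOCALLY FINITE TREES

Claude

*Autonomous unpublished manuscript*

## §0. INTRODUCTION

We prove that the fundamental group of a closed orientable surface of genus at least two acts freely and properly on a product of two regular trees of finite valence, with quasi-isometrically embedded orbits. Fisher, Larsen, Spatzier and Stover [FLSS] asked whether there is a free and proper action on some finite product of trees of bounded valence. To our knowledge none was known, for any number of factors.

The splittings we obtain resemble the amalgam $SL_2(Z[1/p])\cong SL_2(Z)*_{\Gamma_0(p)}SL_2(Z)$ (see [S]), which Adem and Naffah [AN] analyze through the permutation action on the $p+1$ cosets of $\Gamma_0(p)$. Its tree is locally finite because the edge group has finite index. We choose permutation actions, one sphere of the tree at a time, and obtain the genus two group as an amalgam of two copies of a free group along a subgroup of finite index. A counting argument keeps the vertex groups so small that two such amalgams have no nontrivial elliptic element in common. The proof applies to a class of Coxeter groups (Theorem 3.4). Earlier work is discussed at the end.

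## §1. REDUCED WORDS AND PERMUTATION ACTIONS

Let $I$ and $J$ be the two vertex classes of a finite bipartite graph **without 4-cycles**, with $|I|,|J|\ge3$, and write $i\sim j$ for adjacency. Put

$$W=\langle a_i\ (i\in I),\ g_j\ (j\in J)\mid a_i^2=g_j^2=1,\ a_ig_j=g_ja_i\text{ if }i\sim j\rangle .$$

We call the $a_i$ *horizontal* and the $g_j$ *vertical*. By Tits' solution of the word problem (see [D]), a word is reduced unless it has two equal letters separated only by letters commuting with them. Moreover, two reduced words for the same element differ by commutations. Hence $u\in W$ has a well-defined number $|u|_a$ of horizontal letters and $|u|_g$ of vertical letters, with sum $|u|$.

We write $u=u_1\cdot u_2$ for a product in which lengths add, and then call $u_1$ a *prefix* of $u$. Distinct letters of the same kind never commute, so a prefix is determined by its number of letters of each kind. The number $\nu(u)$ of prefixes is therefore at most $(|u|+1)^2$. By cancelling letters one at a time, any $u_1,u_2$ can be written as

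$$u_1=v_1\cdot r,\qquad u_2=r^{-1}\cdot v_2,\qquad u_1u_2=v_1\cdot v_2. \tag{1.1}$$

Call $x$ *cyclically reduced* if it is not of the form $r\cdot x_0\cdot r^{-1}$ with $r\ne1$. By (1.1), the cyclic permutations of a reduced word for such an $x$ are reduced.

We shall make $W$ act on the right on two disjoint $(d+1)$-regular trees $T^+,T^-$ with roots $o^\pm$. The *height* of a vertex is its distance from the root, and $X_n$ is the set of vertices of height at most $n$. A vertex $y$ of positive height has a parent $\partial y$ and $d$ children.

Choose distinct children $o_j^\pm$ $(j\in J)$ of the roots, called *marked* vertices. Let $B_j$ consist of $o_j^+$, $o_j^-$ and their descendants. Let $g_j$ act on each tree by an automorphism of order two exchanging $o^\pm$ with $o_j^\pm$. It lowers height by one on $B_j$ and raises it by one elsewhere. If $y$ and $yg_j$ both have positive height, then $\partial(yg_j)=(\partial y)g_j$.

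The $a_i$ are built in steps. A *stage $n$* $(n\ge1)$ consists of involutions $a_i$ of $X_n$ which exchange the two trees, preserve height and commute with $\partial$. For $i\sim j$ we also require that $a_i$ exchange $o_j^+$ and $o_j^-$, and that $ya_ig_j=yg_ja_i$ whenever $y,yg_j\in X_n$.

A *link* is a pair $\{y,ya_i\}$ together with the label $i$. It is *old* if $y\in B_j$ for some $j\sim i$, and *new* otherwise. To pass from stage $n$ to stage $n+1$ we need a matching between the children of the two ends of each link of height $n$. For an old link the matching is forced:

$$za_i=zg_ja_ig_j. \tag{1.2}$$

This is unambiguous because the $B_j$ are disjoint. It matches the children of $y$ with those of $ya_i$, and it accounts for all the relations required at stage $n+1$. Thus *the matchings over new links may be chosen freely*.

Between positive heights, $\partial$ takes old links to old links and new links to new links. We totally order the new links of each positive height so that $\partial e<\partial e'$ implies $e<e'$.

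**Lemma 1.3**

Given $R$, there is a stage 1, with $d$ as large as we like, having the following property. In the graph of new links of height 1, every cycle and every path between distinct marked vertices has length at least $R$.

**Proof:** The group $\langle a_i\rangle$ is a free product of groups of order two, so it is residually finite. For each non-adjacent pair $(i,j)$ choose an edge $e_{ij}$ labelled $i$ in its Cayley tree, at mutual distances greater than $R$. Take a large finite quotient $Q$ whose Cayley graph is bipartite, has girth greater than $R$, and keeps these distances greater than $R$.

Let the two classes $Q^\pm$ be the unmarked children of $o^\pm$, and take the Cayley edges other than the $e_{ij}$ as links. Join the end of $e_{ij}$ in $Q^\pm$ to $o_j^\mp$ by a link labelled $i$. For $i\sim j$, join $o_j^+$ to $o_j^-$ by a link labelled $i$; these last links are the old ones.

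A cycle which avoids the marked vertices lies in the Cayley graph. Between consecutive marked vertices, a non-backtracking path of new links either travels between two different $e_{ij}$, or joins the ends of one $e_{ij}$ without using it, or contains a cycle of the Cayley graph. In each case its length is at least $R$. ∎

From now on all stages extend such a stage 1. Given a stage $n$, a *walk* is a pair $(y,u)$ such that applying the letters of a reduced word for $u$ successively to $y$ never leaves $X_n$. The least and greatest heights visited are its *bottom* and *top*. It is *closed* if $yu=y$.

A commutation exchanges two parallel links, the higher of which is old. So the endpoint, the bottom, the top and the sequence of new links crossed at the top do not depend on the reduced word. If the bottom is positive, the *projection* $(\partial y,u)$ is a walk lying one level lower.

An *arch of depth $m$* is a walk $(o^\pm,\,g_j\cdot v\cdot g_k)$ with top $m$ which is at height 0 exactly at its start and its end. Suppose that a stretch of a walk leaves height $h$ upwards and ends at its first return to that height. Projecting it $h$ times gives an arch, and we say that the walk *contains* this arch.

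A *circuit* is a closed walk $(y,x)$, with positive bottom and $x$ cyclically reduced, which crosses a new link at its top.

**Lemma 1.4**

(a) Every arch crosses a new link at its top and has at least $R$ horizontal letters.

(b) Every circuit has length at least $R$.

(c) Let $(y,x)$ be closed with bottom at least 2, and let $x\neq1$ be cyclically reduced. If $(y,x)$ is not a circuit, then $x$ is horizontal, $y$ lies in some $B_j$, and $(yg_j,x)$ is a circuit.

**Proof:** At its top an arch reads $g_jvg_k$, where $v$ is horizontal and leads from $B_j$ to $B_k$. An old link with one end in $B_j$ has both ends there, and its letter commutes with $g_j$. If all links of $v$ were old, we would have $k=j$ and the word would not be reduced. Now project $v$ to height 1. A maximal run of new links is then a nonempty non-backtracking path with marked ends, so Lemma 1.3 gives (a).

Let $(y,x)$ be closed with positive bottom, with $x\ne1$ cyclically reduced. If $x$ has a vertical letter, a cyclic permutation starting at a lowest point contains an arch reaching the top. By (a), $(y,x)$ is a circuit of length at least $R$.

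If $x$ is horizontal and crosses a new link, project it to height 1. Either all its links are new and it contains a cycle, or a cyclic permutation starts at a marked vertex and we argue as in (a). This proves (b).

In the remaining case $y$ lies in some $B_j$ and all letters of $x$ commute with $g_j$, so $(yg_j,x)$ is closed. If it had only old links too, the letters of $x$ would commute with a second generator $g_k\ne g_j$. But $x$ has even length, and so involves two different $a_i$. This would give a 4-cycle, proving (c). ∎

Finally, suppose that a walk $(y,u)$ crosses some link twice. Then

$$u=u_1\cdot z\cdot u_2,\qquad z\ne1,\quad u_2\neq1, \tag{1.5}$$

where $(yu_1,z)$ is a closed walk starting at an end of that link. If the two crossings have opposite directions, take for $z$ the part strictly between them. Otherwise include the first crossing in $z$.

## §2. THE WEIGHT OF CLOSED WALKS

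Fix $0<\varepsilon<1$ and put

$$s=\frac1{4|I|},\qquad Y=s^{-1/\varepsilon},\qquad \Lambda=16|J|^2Y^2,\qquad R=\Lambda^{40000}.$$

Fix a stage 1 as in Lemma 1.3 with $d\ge R$. The *weight* of $u$, or of a walk $(y,u)$, is

$$w(u)=s^{|u|_a}\,Y^{|u|_g}.$$

The weight of a set is the sum of the weights of its members. Note that $w(u)\le1$ exactly when $|u|_g\le\varepsilon|u|_a$. Our goal is to make this hold for all arches.

Consider a closed walk with positive bottom which crosses some new link at its top. Call it *thin* if the greatest such link, in our ordering, is crossed exactly once. That link is its *key*. A closed walk whose projection is thin is itself thin, and its key lies over the key of the projection.

A thin walk has *age* 0 unless its projection is thin, in which case its age is one more than that of the projection. Set $\hat w=d^{\,\mathrm{age}/2}\,w$.

We say that a stage $n$ is *good* if the following hold for all $1\le m\le n$, all new links $e$ of height $m$, and all vertices $y$:

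$$A_m:=w(\text{arches of depth }m)\le\Lambda^{-100m}, \tag{2.1}$$

$$\hat w(\text{thin walks with key }e)\le\Lambda^{3m}, \tag{2.2}$$

$$\hat w(\text{thin walks starting at }y\text{ with top }m)\le md\,\Lambda^{3m}. \tag{2.3}$$

Let $P_m\subset W$ be the set of all $u$ occurring in a walk $(y,u)$ with top at most $m$.

**Lemma 2.4**

Suppose that (2.1) holds for all depths up to $m\ge1$. Then:

(a) $w(P_m)\le\Lambda^m$;

(b) the walks from a root to a root with top $m$ have weight at most $8A_m$;

(c) the elements of $P_m$ of length at least $R$ have weight at most $\Lambda^{2m}/R$;

(d) $\sum_{u\in S}\nu(u)w(u)\le\Lambda^{3m}w(S)^{3/4}$ for every $S\subset P_m$.

**Proof:** Call a concatenation of horizontal letters and arches of depth at most $m$ a *level word*. The horizontal letters weigh $1/4$ in total and these arches weigh at most $1/4$. So the level words weigh at most 2. A walk as in (b) is given by a root, a level word, an arch of depth $m$ and another level word. This proves (b).

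In any walk, the vertical letters belonging to no arch first go down and then go up. If the top is at most $m$, there are at most $2m$ of them, and they are separated by level words. Hence

$$w(P_m)\le\sum_{k=0}^{2m}2\,(2|J|Y)^k\le\Lambda^m .$$

Cutting a reduced word for $u\in P_m$ in $k$ places gives $\binom{|u|+k}{k}$ factorizations into $k+1$ elements of $P_m$. Therefore

$$\sum_{u\in P_m}(|u|+1)^kw(u)\le k!\,\Lambda^{(k+1)m}.$$

The case $k=1$ gives (c). The case $k=8$ gives $\sum_{P_m}\nu^4w\le\Lambda^{12m}$, and (d) follows from Hölder's inequality. ∎

The conditions above control thin walks. We now deduce an estimate for all closed walks.

**Proposition 2.5**

In a good stage $n$, let $2\le h\le m\le n$. For each $y$, the closed walks $(y,x)$ with $x\ne1$ and all heights in $[h,m]$ have weight at most

$$N(h,m)=\Lambda^{2m-500(h-1)}.$$

**Proof:** We show by induction on $m$ that, for $1\le h\le m$ and every $y$,

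$$w(\text{circuits starting at }y\text{ with bottom }h\text{ and top }m)\le2^{-m}\Lambda^{-500h}. \tag{2.6}$$

First we check that (2.6), for all tops up to $m$, implies the proposition for $m$. Consider the nontrivial cyclically reduced closed walks at a given vertex with heights in $[h,m]$. Summing (2.6), the circuits among them weigh at most $\Lambda^{-500h}$. By Lemma 1.4(c) the others weigh at most $\frac12\Lambda^{-500(h-1)}$. The total is at most $\Lambda^{-500(h-1)}$.

A general $x$ is $r\cdot x_0\cdot r^{-1}$, with $x_0\ne1$ cyclically reduced and closed at $yr$. Since $\sum_{r\in P_m}w(r)^2\le\Lambda^{2m}$, the bound $N(h,m)$ follows.

For (2.6) we distinguish three cases.

*Case 1: $m\ge10h$.* Put $D=m-h$. Write $x=x_1\cdot x_2$ with $yx_1$ of height $h$, and let $u=x_2\cdot x_1$. Projecting $(yx_1,u)$ $h$ times gives a walk from a root to a root with top $D$. Moreover $x$ is determined by $u$ and one of its prefixes. By Lemma 2.4(b) and (d), the circuits weigh at most

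$$\Lambda^{3D}(8\Lambda^{-100D})^{3/4}\le\Lambda^{-71D}.$$

This suffices, as $71D\ge m+500h$.

*Case 2: $m<10h$ and $h<60$.* By Lemmas 1.4(b) and 2.4(c), the circuits weigh at most $\Lambda^{1200}/R$. This is less than $\Lambda^{-m-500h}$.

*Case 3: $m<10h$ and $h\ge60$.* Put $k=\lfloor h/10\rfloor$ and $\bar y=\partial^ky$. If $(\bar y,x)$ is thin, then $(y,x)$ is thin of age at least $k$. Since $k/2-1\ge h/40$, condition (2.3) shows that these circuits weigh at most

$$m\Lambda^{3m}d^{\,1-k/2}\le\Lambda^{40h}d^{-h/40}\le\Lambda^{-960h}.$$

Otherwise $(\bar y,x)$ crosses a link twice, and $x=u_1\cdot z\cdot u_2$ as in (1.5). As $x$ is cyclically reduced, $z'=u_1u_2$ is nontrivial. Applying (1.1) we get

$$x=v_1\cdot r\cdot z\cdot r^{-1}\cdot v_2,\qquad z'=v_1\cdot v_2,\qquad w(x)=w(z')\,w(r)^2\,w(z).$$

Both $(\bar y,z')$ and $(\bar yv_1r,z)$ are nontrivial closed walks with heights in $[h-k,m-k]$. The induction hypothesis applies to them, with

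$$N=N(h-k,m-k)\le\Lambda^{20h-450h+500}\le\Lambda^{-420h}.$$

Sum first over $z$, then over $r$, and then over $z'$ and its prefix $v_1$, using Lemma 2.4(a) and (d). These circuits weigh at most

$$N\cdot\Lambda^{2m}\cdot\Lambda^{3m}N^{3/4}\le\Lambda^{-685h}.$$

The two contributions add up to less than $\Lambda^{-510h}\le2^{-m}\Lambda^{-500h}$. ∎

## §3. CONSTRUCTION OF THE ACTIONS

**Proposition 3.1**

Our stage 1 is good, and every good stage $n$ extends to a good stage $n+1$.

**Proof:** Suppose that (2.1) holds up to depth $m$. A thin walk with a given key is determined by the direction in which it crosses the key and by its parts before and after the crossing. So Lemma 2.4(a) gives, for $e$ of height $m$,

$$w(\text{thin walks with key }e)\le2\Lambda^{2m},\qquad w(\text{thin walks at }y\text{ with top }m)\le\Lambda^m. \tag{3.2}$$

By Lemma 1.4(a), $A_1\le2|J|^2Y^2\sum_{k\ge R}4^{-k}\le\Lambda^{-100}$. Thin walks with top 1 have age 0, so (3.2) shows that stage 1 is good.

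Now take a good stage $n$. Define the matchings over old links of height $n$ by (1.2). We choose those over new links at random, one at a time in increasing order.

*The choice at a link $e$.* Let $(y,x)$ be thin with key $e$, and write $x=x_1\cdot a_i\cdot x_2$ at the crossing. For each child $\tilde y$ of $y$, the vertices $\tilde yx_1$ and $\tilde yx_2^{-1}$ are determined by earlier choices. They are children of the two ends of $e$, and $(\tilde y,x)$ will be closed exactly when we match them. As $\tilde y$ varies these pairs form a perfect matching, which we associate with $(y,x)$.

For children $z,z'$ of the two ends of $e$, let $M(z,z')$ be the $\hat w$-weight of the thin walks with key $e$ whose associated matching contains $\{z,z'\}$. By (2.2), each row and column of the $d\times d$ matrix $M$ has sum at most $\Lambda^{3n}$.

Call a pair *light* if $M(z,z')\le4\Lambda^{3n}/d$. The light pairs form a bipartite graph of minimum degree at least $3d/4$. By Hall's theorem, a bipartite graph with $d$ vertices on each side and minimum degree at least $d/2$ has a perfect matching. Removing matchings one at a time, we find at least $d/4$ disjoint light perfect matchings, and we choose one of them uniformly. Thus only light pairs are used, and

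$$\Pr(\text{a given pair is matched}\mid\text{earlier choices})\le4/d. \tag{3.3}$$

The conditions for $m\le n$ are unaffected by these choices. We verify them for $m=n+1$.

*Condition (2.1).* An arch of depth $n+1$ has the form $(o,\,g_j\cdot v\cdot g_k)$, where $(o,v)$ is a walk from a root to a root with top $n$, and $|v|\ge R$. If $n<30$, Lemma 2.4(c) gives

$$A_{n+1}\le2|J|^2Y^2\Lambda^{2n}/R\le\Lambda^{-100(n+1)}.$$

So let $n\ge30$. By Lemma 1.4(a), $(o,v)$ crosses a new link of height $n$. Let $e$ be the greatest such link.

Suppose that $e$ is crossed once, and fix $j$ and $k$. To obtain an arch, $v$ must lead from the marked vertex with index $j$ to the one with index $k$ without reaching height 0. Follow $v$ forwards from the first of these and backwards from the second, as far as the crossing of $e$. This uses only earlier choices. It either rules out the arch or singles out one pair which must be matched over $e$.

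By (3.3) and Lemma 2.4(b), the expected weight of all these arches is at most

$$|J|^2Y^2\cdot\frac4d\cdot8A_n=\frac{2\Lambda A_n}{d}.$$

With probability at least $1/2$ their weight is therefore at most $4\Lambda A_n/d\le\frac12\Lambda^{-100(n+1)}$.

Suppose instead that $e$ is crossed at least twice. Then $v=u_1\cdot z\cdot u_2$ as in (1.5), with $z$ closed at a vertex of height $n$. For a given root, those $v$ for which $z$ stays at heights at least $n/4$ weigh at most

$$\Lambda^{2n}N(\lceil n/4\rceil,n)\le\Lambda^{500-121n},$$

by Proposition 2.5. If $z$ descends below $n/4$, then $v$ contains two disjoint arches of depth $n-\lfloor n/4\rfloor\ge3n/4$. Such $v$ weigh at most $\Lambda^{3n}\Lambda^{-150n}$. Hence, whatever the choices, the corresponding arches of depth $n+1$ weigh at most

$$2|J|^2Y^2\,(\Lambda^{500-121n}+\Lambda^{-147n})\le\tfrac14\Lambda^{501-121n}\le\tfrac14\Lambda^{-100(n+1)}.$$

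So (2.1) holds with probability at least $1/2$. When it does, (3.2) bounds the thin walks with top $n+1$ and age 0.

*Condition (2.2).* A new link $\{z,z'\}$ of height $n+1$ is a light pair. The thin walks of positive age with this key have $\hat w$-weight $\sqrt d\,M(z,z')\le4\Lambda^{3n}/\sqrt d$. Adding $2\Lambda^{2n+2}$ for those of age 0, we stay below $\Lambda^{3n+3}$.

*Condition (2.3).* Fix $\tilde y\in X_{n+1}$ of height at least 2; no walk of positive age starts at any other vertex. Let $y=\partial\tilde y$. For a new link $e$ of height $n$, let $\ell_e$ be the $\hat w$-weight of the thin walks $(y,x)$ with key $e$. Let $\xi_e$ be the $\hat w$-weight of those among them for which $(\tilde y,x)$ is closed.

The variable $\xi_e$ is known once the choice at $e$ is made. By (2.2), (3.3) and (2.3),

$$0\le\xi_e\le\Lambda^{3n},\qquad E(\xi_e\mid\text{earlier choices})\le\frac{4\ell_e}d,\qquad\sum_e\ell_e\le nd\,\Lambda^{3n}.$$

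Using $\exp(t)\le1+2t$ on $[0,1]$ and conditioning successively, we obtain

$$E\,\exp\Big(\Lambda^{-3n}\sum_e\xi_e\Big)\le\exp(8n).$$

There are at most $d^{\,n+2}$ vertices $\tilde y$. By Markov's inequality, with probability at least $1-1/d$ all of them satisfy

$$\sum_e\xi_e\le\big(8n+(n+3)\log d\big)\Lambda^{3n}\le(n+1)\sqrt d\,\Lambda^{3n}.$$

The thin walks of positive age at $\tilde y$ with top $n+1$ have $\hat w$-weight $\sqrt d\sum_e\xi_e$. Adding $\Lambda^{n+1}$ for those of age 0, we stay below $(n+1)d\,\Lambda^{3n+3}$.

All three conditions hold with probability at least $1/2-1/d>0$, so a good extension exists. ∎

The union of an increasing sequence of good stages is an action of $W$ on $T^+\sqcup T^-$. By (2.1) every arch $\alpha$ has weight at most 1, so $|\alpha|_g\le\varepsilon|\alpha|_a$. In a walk starting at $o^+$, each vertical letter outside the maximal arches goes up. Hence

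$$|u|_g-\varepsilon|u|_a\ \le\ \mathrm{height}(o^+u)\ \le\ |u|_g\qquad\text{for all }u\in W.$$

Let $W_0\subset W$ be the subgroup of index four on which $|u|_a$ and $|u|_g$ are both even. It preserves $T_1=T^+$ and acts on it without inversions. Every finite subgroup of $W$ is conjugate into one generated by pairwise commuting generators (see [D]), so $W_0$ is torsion-free.

Our hypotheses are symmetric in $I$ and $J$. Exchanging them gives a second tree $T_2$, for which the inequality above holds with $a$ and $g$ interchanged. Adding the two inequalities shows that the diagonal action is proper, and it is free because $W_0$ is torsion-free. We have proved

**Theorem 3.4**

Let $W$ be the right-angled Coxeter group of a finite bipartite graph without 4-cycles, with at least three vertices in each class, and let $0<\varepsilon<1$. Then $W_0$ acts on two regular trees $T_1,T_2$ of finite valence, with base vertices $o_1,o_2$, so that

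$$(1-\varepsilon)|u|\ \le\ \mathrm{dist}(o_1,o_1u)+\mathrm{dist}(o_2,o_2u)\ \le\ |u|\qquad\text{for all }u\in W_0.$$

In particular the diagonal action on $T_1\times T_2$ is free and proper, and its orbit maps are quasi-isometric embeddings. ∎

Now take $I=J=\{1,2,3\}$, with $i\sim j$ when $i\ne j$. Then $W$ is the reflection group of a right-angled hyperbolic hexagon. The subgroup $W_0$ is torsion-free, preserves orientation and has a fundamental domain of area $4\pi$. So it is the fundamental group of the closed surface of genus two. The groups of higher genus are subgroups of finite index in it, and we obtain

**Theorem 3.5**

The fundamental group of every closed orientable surface of genus at least two acts freely and properly on a product of two regular trees of finite valence. The action preserves the factors and has quasi-isometrically embedded orbits. ∎

Two factors are necessary, since a group acting freely on one tree is free.

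In genus two the resulting splittings have exactly the shape of the amalgam for $SL_2(Z[1/p])$. The links of height 1 form a connected graph, because each Cayley edge deleted in Lemma 1.3 was replaced by a path through $o_j^-$ and $o_j^+$. So the stabilizer $F$ of $o^+$ in $W_0$ is transitive on the $d+1$ edges at $o^+$. Conjugating by $g_j$, the same holds at $o_j^+$. An edge is therefore a fundamental domain, and by [S, I.4.1]

$$W_0\cong F*_{F_0}F,$$

where both embeddings of $F_0$ have index $d+1$. The group $F$ is nontrivial and of infinite index, hence free. Its rank is infinite, for otherwise the Mayer–Vietoris sequence would give $-2=\chi(W_0)=(1-d)\chi(F)\ge0$. The vertex groups of the two splittings are thus infinite commensurated subgroups of a surface group with trivial intersection.

*Remarks*:

Without local finiteness, proper actions of Coxeter groups on products of trees are due to Dranishnikov and Januszkiewicz [DJ]. Without equivariance, Buyalo, Dranishnikov and Schroeder [BDS] embed every hyperbolic group quasi-isometrically in a product of binary trees.

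The closest earlier work is [FLSS], which gives obstructions and an arithmetic criterion for existence, and that of Button [Bu], which gives further evidence that surface groups should have such actions. Brody, Fisher, Mj and van Limbeek [BFML] relate the version of the problem for $p$-adic groups to the Greenberg–Shalom question on commensurators. Our actions are not constructed inside algebraic groups, and they do not settle that version.

Choosing tree automorphisms at random is familiar from Abért and Glasner [AG], and building graphs by successive lifts from Bilu and Linial [BL]. Controlling many constraints through a single weighted sum goes back to Erdős and Selfridge [ES]. We have made no attempt to keep the valence small.
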